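\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{pro}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{teo}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{de}{Definition}
\newtheorem{rem}{Remark}
\newtheorem{exa}{Example}

\newcommand{\p}{\mathfrak p}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\M}{\mathbf M}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\fpt}{fpt}
\DeclareMathOperator{\hgt}{ht}

\title[Hasse--Witt ranks and jumping numbers modulo $p$]{The mean rank of Hasse--Witt matrices and the jumping numbers of a plane curve modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
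We prove that the Hasse--Witt matrices of a $g$-dimensional abelian variety over a number field have rank at least $g/2$ on average over the primes. The bound is sharp, and it has sharp versions for subspaces and for eigenspaces of endomorphisms. We deduce that, on average, at least half of the $F$-jumping numbers of a reduced plane curve have the first digit in base $p$ predicted by characteristic zero. This proportion is also sharp.
\end{abstract}

\maketitle

\section*{Introduction}

Let $f$ define a reduced germ of plane curve. Its multiplier ideals $\cJ(f^t)$ decrease with $t$, and the values where they change are the jumping numbers. The smallest one is the log-canonical threshold $\lct(f)$. These numbers can be read from a log resolution. Galindo, Hernando and Monserrat \cite{GHM} located a vertex of the dual graph that computes $\lct(f)$ and obtained a closed formula, valid in every characteristic (see also \cite{Lee} for one branch).

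In characteristic $p$, the Frobenius map produces a second family of ideals, the test ideals $\tau(f^t)$, with their $F$-jumping numbers and their $F$-pure threshold $\fpt(f)$. If $f$ has algebraic coefficients and is reduced modulo $p$, these invariants tend to those of characteristic zero as $p$ grows \cite{HY,MTW}. For a given prime, however, the dual graph does not determine them. Musta\c t\u a and Srinivas \cite{MS} conjectured that test ideals and multiplier ideals coincide for infinitely many primes; the version for thresholds is in \cite{MTW}. The dependence on $p$ has been computed for several special families, see for instance \cite{Hara,Hern,BS}.

The difficulty is arithmetic. Taken over all dimensions, the conjecture of \cite{MS} is equivalent to the weak ordinarity conjecture \cite{MS,M2}. For a plane curve the relevant objects are the Hasse--Witt matrices of cyclic covers of the exceptional divisors, which have arbitrarily large genus. A conjecture attributed to Serre predicts that an abelian variety $A$ of dimension $g$ over a number field has many ordinary primes, that is, primes where its Hasse--Witt matrix has rank $g$. This is known for $g\leq2$ \cite{Ogus}, and under special hypotheses on the Mumford--Tate group or the endomorphisms \cite{Pink,Fite}. For an arbitrary $A$ with $g\geq 2$, the argument of \cite{Ogus} gives rank at least $2$. We know of no general bound that grows with $g$.

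Our main result, Theorem \ref{main}, shows that the mean rank is at least $g/2$. More precisely, the mean rank on any fixed subspace is at least half its dimension, and there is a refinement for eigenspaces of endomorphisms. Both bounds are attained. Theorem \ref{curves} applies this to all the jumping numbers in $(0,1)$ of all reduced plane curves over number fields. For the log-canonical threshold $c<1$ it says that
$$f^{\lfloor pc\rfloor}\notin (x^p,y^p)$$
for at least half of the primes, whatever the curve. The curves $x^a+y^b$ show that one half cannot be improved.

We do not prove the conjectures of Serre and of Musta\c t\u a--Srinivas. We bound the rank of the Hasse--Witt matrix and not that of its iterates, and our means are lower logarithmic ones. Equality of test ideals and multiplier ideals just below a jumping number is obtained only under a numerical condition on the dual graph.

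The use of transcendence methods to study $p$-th powers of vector fields is due to D.~and G.~Chudnovsky \cite{CC} and was developed by Bost \cite{Bost}. Work of Gasbarri \cite{Gas}, Herblot \cite{Her} and Tang \cite{Tang} gives versions for sets of primes of large density, and is the closest to ours. Those results concern a fixed subspace which is stable under $p$-th powers. A drop in rank provides no such subspace, because the kernel moves with $p$. We deal with this by means of the absolute Siegel lemma \cite{RT}. It supplies a single algebraic direction which is close to the moving kernel at the right proportion of the places above the primes up to a given bound. We then estimate a Wronskian along that direction.

Section \ref{prel} fixes the notation. The results are stated in Section \ref{res}, together with examples. Section \ref{proofs} contains the proofs: Lemmas \ref{zero} to \ref{padic} lead to Proposition \ref{core}, which implies Theorem \ref{main}, and Lemmas \ref{cartier} and \ref{split} reduce Theorem \ref{curves} to Theorem \ref{main}.

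\section{Preliminaries}\label{prel}

Throughout, $K$ is a number field, $\p$ is a prime of $K$, and $p$ is the rational prime below it. ``Almost all'' means all but finitely many. The absolute value at a place $w$ extends the usual one on $\Q$, and $w$ has weight $n_w=[K_w:\Q_w]/[K:\Q]$.

\begin{de}
The \emph{mean} of a bounded real function $\psi$, defined at almost all $\p$, is
$$\M(\psi)=\liminf_{x\to\infty}\frac1{\log x}\sum_{p\leq x}\frac{\log p}{p}\sum_{\p\mid p}n_\p\,\psi(\p).$$
The \emph{lower density} of a set $\cP$ of primes is $\M(1_\cP)$. If this lower limit is a positive limit, we call it the \emph{density} of $\cP$ and set $\M_\cP(\psi)=\M(\psi1_\cP)/\M(1_\cP)$.
\end{de}

Means are superadditive and do not change when $K$ is replaced by a finite extension. For a number field $L$ and an embedding $\sigma:L\to K$, let $\cP_\sigma$ be the set of primes $\p$ at which $\sigma(\cO_L)$ reduces into $\mathbb F_p$. By Mertens' theorem for $L$, it has density $1/[L:\Q]$. For $L=\Q(\zeta_N)$ this is, up to a finite set, the set $\cP_N$ defined by $p\equiv1\pmod N$.

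Let $A$ be an abelian variety over $K$. We view $\Lie A$ as the space of invariant derivations of $A$; they commute. At a prime of good reduction, $v\mapsto v^p$ is a $p$-linear endomorphism of $\Lie A_\p$. If $A$ is the Picard variety of a smooth projective curve $Y$, it is the action of Frobenius on $H^1(Y_\p,\cO)$ \cite[\S15]{Mum}.

\begin{de}
Let $V,U\subseteq\Lie A$ be subspaces. They have well-defined reductions $V_\p,U_\p$ for almost all $\p$. We write $\rho_\p(V,U)$ for the rank of
$$V_\p\longrightarrow \Lie A_\p/U_\p,\qquad v\mapsto v^p,$$
and $\rho_\p(V)=\rho_\p(V,0)$. Thus $\rho_\p(\Lie A)$ is the rank of the Hasse--Witt matrix, and $a(A_\p)=\dim A-\rho_\p(\Lie A)$ is the $a$-number.
\end{de}

Now let $f\in K[x,y]$ define a reduced singular germ at the origin, with local ring $R=K[x,y]_{(x,y)}$. Let $\pi:X\to\operatorname{Spec}R$ be its minimal log resolution. We enlarge $K$ so that all exceptional components and intersection points are defined over $K$. Write $F=\sum b_jE_j$ for the total transform of the curve, in which the strict transform has coefficient $1$, and $K_\pi=\sum a_jE_j$ for the relative canonical divisor. Then
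$$\cJ(t):=\cJ(f^t)=\pi_*\cO_X(K_\pi-\lfloor tF\rfloor),\qquad \lct(f)=\min_j\frac{a_j+1}{b_j}.$$

For $0<\lambda<1$, put $\cJ(\lambda^-)=\cJ(\lambda-\epsilon)$ with $\epsilon>0$ small. The \emph{multiplicity} of $\lambda$ is $m(\lambda)=\dim \cJ(\lambda^-)/\cJ(\lambda)$, which is positive exactly when $\lambda$ is a jumping number. Let $Z_\lambda$ be the reduced union of the $E_j$ with $\lambda b_j\in\Z$; all of them are exceptional. For $E_j\subseteq Z_\lambda$ define the integers
$$h_j=\max\Big\{0,\sum_{i\sim j}\{\lambda b_i\}-1\Big\},\qquad h_j'=\max\Big\{0,\sum_{i\sim j}\{-\lambda b_i\}-1\Big\}.$$
The sums have one term for each point where $E_j$ meets another component $E_i$, and $\{\cdot\}$ inside them is the fractional part. We set
$$\varepsilon(\lambda)=\sum_{E_j\subseteq Z_\lambda,\ h_j>0}\frac{h_jh_j'}{h_j+h_j'}.$$
This number depends only on the dual graph.

\begin{exa}\label{ord}
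For an ordinary point of multiplicity $n\geq3$, the jumping numbers in $(0,1)$ are $l/n$ with $2\leq l<n$. The only exceptional divisor has $h=l-1$ and $h'=n-l-1$. Hence $m(l/n)=l-1$ and $\varepsilon(l/n)=(l-1)(n-l-1)/(n-2)$.
\end{exa}

For almost all $\p$, the resolution and the ideals $\cJ(t)$, $0\leq t\leq1$, reduce to the corresponding objects for $f_\p\in R_\p$, where $R_\p$ is the local ring of the origin over the residue field. Write $\tau_\p(t)=\tau(f_\p^t)$, and let $\kappa:R_\p\to R_\p$ be the trace of Frobenius with respect to $dx\wedge dy$. We use two standard facts.
\begin{itemize}
\item[(T1)] $\tau_\p(a/p^e)=\kappa^e(f_\p^aR_\p)$ for all integers $a,e\geq0$ \cite[Lemma 2.1]{BMS}.
\item[(T2)] For almost all $\p$, $\tau_\p(t)\subseteq\cJ(t)_\p$ for every $t$. For each fixed rational $t$, equality holds for almost all $\p$ \cite[Theorems 3.4 and 6.8]{HY}.
\end{itemize}
So, counting multiplicities, exactly $m(\lambda)$ of the $F$-jumping numbers tend to $\lambda$ as $p$ grows, and they are at most $\lambda$.

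\begin{de}
For a jumping number $\lambda\in(0,1)$ and almost all $\p$, set
$$m_\p(\lambda)=\dim\ \tau_\p\big(\lfloor p\lambda\rfloor/p\big)\big/\tau_\p(\lambda).$$
\end{de}

By (T2), $0\leq m_\p(\lambda)\leq m(\lambda)$. Among the $F$-jumping numbers tending to $\lambda$, the integer $m_\p(\lambda)$ counts those whose non-terminating expansion in base $p$ has the same first digit as that of $\lambda$.

\section{Results}\label{res}

\begin{teo}\label{main}
Let $A$ be an abelian variety of dimension $g\geq1$ over a number field $K$.

\textbf{(1)} Every subspace $V\subseteq\Lie A$ satisfies
$$\M\big(\rho_\p(V)\big)\geq\frac{\dim V}{2}.$$

\textbf{(2)} Let a number field $L$ act on $A$ up to isogeny, and put $r=2g/[L:\Q]$. Let $\sigma:L\to K$ be an embedding, and let $h$ be the dimension of the $\sigma$-eigenspace $V_\sigma\subseteq\Lie A$. Then
$$\M_{\cP_\sigma}\big(\rho_\p(V_\sigma)\big)\geq\frac{h^2}{r}.$$
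\end{teo}

When the primes of $K$ are ordered by their norms, we obtain the following statement.

\begin{cor}\label{anumber}
Every abelian variety $A$ of dimension $g$ over a number field satisfies
$$\sum_{N\p\leq x}a(A_\p)\frac{\log N\p}{N\p}\leq\Big(\frac g2+o(1)\Big)\log x,$$
the sum being over primes of good reduction. In particular, the Hasse--Witt matrix has rank at least $\lceil g/2\rceil$ on a set of primes of positive lower logarithmic density.
\end{cor}

\begin{rem}
These bounds are sharp. Suppose that $A$ has complex multiplication by a field $L'$, with type $\Phi$. For almost all $\p$, the $p$-th power map is non-zero on the eigenline of $\varphi\in\Phi$ exactly when $\mathrm{Frob}_\p\circ\varphi\in\Phi$. By Chebotarev's theorem this has density $1/2$, which gives equality in (1) for $V=\Lie A$. If $L\subseteq L'$ and $\varphi$ extends $\sigma$, it has relative density $h/r$ in $\cP_\sigma$, which gives equality in (2). Powers of a CM elliptic curve over $\Q$ give equality in Corollary \ref{anumber}.
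\end{rem}

We now state the result for plane curves.

\begin{teo}\label{curves}
Let $f\in K[x,y]$ define a reduced germ, and let $\lambda\in(0,1)$ be a jumping number with denominator $N$. Then:

\textbf{(1)} $\M\big(m_\p(\lambda)\big)\geq m(\lambda)/2$.

\textbf{(2)} $\M_{\cP_N}\big(m_\p(\lambda)\big)\geq m(\lambda)-\varepsilon(\lambda)$.

\textbf{(3)} Let $\lambda_0$ be the preceding jumping number, or $0$ if there is none. The primes $\p\in\cP_N$ such that $\tau_\p(t)=\cJ(t)_\p$ for all $t\in[\lambda_0,\lambda]$ have relative lower density at least $1-\varepsilon(\lambda)$ in $\cP_N$.
\end{teo}

\begin{cor}\label{threshold}
Assume that $c=\lct(f)<1$, and let $N$ be its denominator.
\begin{itemize}
\item[(a)] The primes with $f_\p^{\lfloor pc\rfloor}\notin(x^p,y^p)$, that is, with $\fpt(f_\p)>\lfloor pc\rfloor/p$, have lower density at least $1/2$.
\item[(b)] Let $E_k$ compute $c$, for instance the divisor found in \cite[Theorem 1]{GHM}, and suppose that it meets the rest of $F$ in $n$ points. The primes $\p\in\cP_N$ with $\fpt(f_\p)=c$ have relative lower density at least $1/\max\{1,n-2\}$.
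\end{itemize}
\end{cor}

\begin{exa}
Let $f=x^a+y^b$ with $c=1/a+1/b<1$, and let $p$ be large. No binomial coefficient of $f^{\lfloor pc\rfloor}$ vanishes modulo $p$. So the condition in (a) reads $\lfloor p/a\rfloor+\lfloor p/b\rfloor=\lfloor pc\rfloor$, or $\{p/a\}+\{p/b\}<1$. This sum is not $1$, and it changes from $s$ to $2-s$ when the class of $p$ modulo $ab$ is replaced by its opposite. The density is therefore exactly $1/2$. Thus Corollary \ref{threshold}(a) and Theorem \ref{curves}(1) are sharp.
\end{exa}

\begin{exa}
In Example \ref{ord}, with $n\geq4$, the jumping number $\lambda=1-2/n$ has multiplicity $n-3$ and $\varepsilon(\lambda)=1-1/(n-2)$. Whatever the tangent directions and the higher order terms, $\lambda$ is an $F$-jumping number of full multiplicity $n-3$ for a proportion at least $1/(n-2)$ of the primes in $\cP_N$.
\end{exa}

\section{Proofs}\label{proofs}

\subsection{Theorem \ref{main}: auxiliary results and proof}

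Both parts follow from the next statement.

\begin{pro}\label{core}
Let $V,U\subseteq\Lie A$ be subspaces of dimensions $h\geq1$ and $u\geq0$, with $V\cap U=0$. Assume that every abelian subvariety $B$ of $A_{\overline K}$ other than $0$ and $A_{\overline K}$ satisfies
\begin{equation}\label{stable}
u_B:=\dim\big((U+\Lie B)/\Lie B\big)>\frac ug\dim(A/B).
\end{equation}
Then $\M\big(\rho_\p(V,U)\big)\geq h(g-u)/2g$.
\end{pro}

Note that $u<g$. Fix a projectively normal embedding of $A$ and a hyperplane section $\Theta$ not containing $0$. Let $x_1,\ldots,x_m$ be affine coordinates on $A\setminus\Theta$ that vanish at $0$. Choose a basis $\partial_1,\ldots,\partial_g$ of $\Lie A$ whose first $h$ elements span $V$ and whose last $u$ elements span $U$. After multiplying it by an integer, we may assume that it preserves the subring $\mathcal R=\cO_K[x_1,\ldots,x_m]$ of $K(A)$. For $\beta\in\Z_{\geq0}^u$, let $\partial_U^\beta$ be the corresponding monomial in the last $u$ derivations.

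Let $S$ be a finite set of rational primes with the following property: for $p\notin S$, every $\p\mid p$ is unramified and of good reduction, $\mathcal R/\p\mathcal R$ is the ring of an open subset of $A_\p$, and the $\partial_i$ reduce to a basis of $\Lie A_\p$.

We need two published results. The first is Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{Ph}, for one point of the group $G=\mathbb G_a\times A_\C$. Let $t$ be the coordinate on $\mathbb G_a$. For integers $T,D\geq1$, let $\mathcal E(T,D)$ be the space spanned by the functions $t^i\phi$, where $0\leq i<T$ and $\phi$ is a monomial of degree at most $D$ in $x_1,\ldots,x_m$. Its dimension is at least $TD^g$.

\begin{lem}\label{zero}
There is a constant $C_0\geq1$, depending only on the embedded variety $A_\C$, with the following property. Let $W\subseteq\Lie G$ be a subspace and $T_1\geq1$ an integer. Suppose that a non-zero element of $\mathcal E(T,D)$ vanishes to order greater than $(g+1)T_1$ along $W$ at some point of $\mathbb G_a\times(A\setminus\Theta)$. Then there is a proper connected subgroup $G'=\mathbb G_a^{\delta}\times B$, with $\delta\in\{0,1\}$, such that
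\begin{equation}\label{phil}
T_1^{\,e}\leq C_0\,T^{1-\delta}D^{\dim(A/B)},\qquad e=\dim W/(W\cap\Lie G').
\end{equation}
\end{lem}

(In \cite{Ph} the point is the origin. A translation only replaces $D$ by a bounded multiple.)

The second result is the absolute Siegel lemma of Roy and Thunder \cite[\S6]{RT}. Suppose that a norm $\|\cdot\|_w$ on $V\otimes\overline{K_w}$ is given at each place $w$ of $K$. At infinite places it is the Euclidean norm in the basis $\partial_1,\ldots,\partial_h$. At a finite place it has the form $\|\sum y_iv_i\|_w=\max_i r_i|y_i|_w$, where the $r_i$ are rational powers of $p$ and $v_1,\ldots,v_h$ is a basis of $\sum_{i\leq h}\cO_{K_w}\partial_i$. Put $\nu_w=\sum_i\log r_i$, and assume that all $r_i=1$ for almost all $w$. For a non-zero $v\in V\otimes\overline K$, let $\hgt(v)=\sum_w n_w\log\|v\|_w$, the sum being over the places of a field of definition of $v$.

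\begin{lem}\label{siegel}
There is a non-zero $v\in V\otimes\overline K$ with
$$h\cdot\hgt(v)\leq\sum_{\p}n_\p\nu_\p+C(h),$$
where $C(h)$ depends only on $h$.
\end{lem}

Indeed, over a finite extension in which the $r_i$ are absolute values, $\hgt$ is the logarithm of a twisted height in the sense of \cite{RT}, and the constant there does not depend on the field.

\medskip

We now construct the Wronskians. Fix an integer $k\geq4g$. Let $Q\geq1$ be a constant depending on $k$, to be chosen in Lemma \ref{nonzero}, and let $T$ be a large integer. Constants implied by $O(\cdot)$ may depend on $k$ and on the data fixed above, but on nothing else. Put
$$D=\lceil QT^{u/g}\rceil,\qquad \Lambda=\{(a,\beta)\in\Z_{\geq0}\times\Z_{\geq0}^u\mid a+k|\beta|\leq kT\},\qquad \ell=\operatorname{card}\Lambda.$$
For a vector $v$ of $V$, with coordinates in any extension of $K$, let $\mathbf W(v)$ be the following matrix of functions on $A\setminus\Theta$. Its rows are indexed by $\Lambda$, and its columns by the pairs $(i,\phi)$ occurring in the definition of $\mathcal E(T,D)$. The entry is $v^{a-i}\partial_U^\beta\phi/(a-i)!$ if $a\geq i$, and $0$ otherwise. Equivalently, it is
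\begin{equation}\label{entry}
\frac1{a!}(\partial_t+v)^a\partial_U^\beta(t^i\phi)\Big|_{t=0}=\text{the coefficient of $s^a$ in }\ s^i\exp(sv)\,\partial_U^\beta\phi .
\end{equation}

By an \emph{admissible form} we mean a function
$$\xi(v)=\big(\partial^\gamma\Delta(v)\big)(0),$$
where $\Delta(v)$ is the $\ell\times\ell$ minor of $\mathbf W(v)$ on a fixed set of columns, and $\partial^\gamma$ is a monomial in $\partial_1,\ldots,\partial_g$ with $|\gamma|\leq \ell D\deg A$. It is a homogeneous polynomial on $V$ with coefficients in $K$, of degree
$$d=\sum_{\rm rows}a-\sum_{\rm columns}i.$$

For fixed $\beta$, the average of $a$ is $k(T-|\beta|)/2$, and the values of $\beta$ with a larger average carry more rows. Since the average of $T-|\beta|$ over $|\beta|\leq T$ is $T/(u+1)$, we get $\sum a\geq \ell kT/2g$. Also $\sum i\leq\ell T\leq \ell kT/4g$. Hence
\begin{equation}\label{degree}
d\geq \ell kT/4g .
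\end{equation}

The next lemma turns a zero estimate into an interpolation statement; see \cite{FN} for this kind of passage.

\begin{lem}\label{nonzero}
One can choose $Q$ so that, for all large $T$ and every non-zero $v\in V\otimes\C$, some admissible form does not vanish at $v$.
\end{lem}

\begin{proof}
Let $W$ be spanned by $\partial_t+v$ and $U$, and put $T_1=\lceil 2C_0(TD^g)^{1/(u+1)}\rceil$. As $D^g\geq T^u$, we have $T_1\geq2C_0T$. We check that (\ref{phil}) fails for every proper $G'$.
\begin{itemize}
\item If $B=0$, then $e=u+1$, because $v\notin U\otimes\C$. We have $T_1^{u+1}>C_0TD^g$.
\item If $B=A$, then $\delta=0$ and $e=1$. We have $T_1>C_0T$.
\item Otherwise put $g'=\dim(A/B)$. By (\ref{stable}), $e\geq 1-\delta+u_B\geq1-\delta+(ug'+1)/g$. The right side of (\ref{phil}) is at most $C_0(2Q)^gT^{1-\delta+ug'/g}$. This is less than $T_1^{\,e}$ for $T$ large, independently of $v$ and $B$.
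\end{itemize}
So no non-zero element of $\mathcal E=\mathcal E(T,D)$ vanishes at a point to order greater than $(g+1)T_1$ along $W$.

For $\alpha=(a,\beta)\in\Z_{\geq0}^{u+1}$, apply $(\partial_t+v)^a\partial_U^\beta$ to a basis of $\mathcal E$. This gives a row vector $\mathbf r_\alpha$ over the field $\C(G)$. Fix a monomial order refining the total degree, and let $\Gamma$ be the set of $\alpha$ such that $\mathbf r_\alpha$ is not a $\C(G)$-linear combination of earlier rows. By the previous paragraph, $\Gamma$ has $\dim\mathcal E$ elements, and each has $|\alpha|\leq(g+1)T_1$. Differentiating a linear relation shows that the complement of $\Gamma$ is stable under increasing any coordinate.

Suppose that $(kT,\ldots,kT)\notin\Gamma$. Then every element of $\Gamma$ has a coordinate smaller than $kT$, so
$$TD^g\leq(u+1)kT\big((g+1)T_1+1\big)^u\leq C_1kT\,(TD^g)^{u/(u+1)},$$
where $C_1$ depends only on $C_0$ and $g$. This implies $Q^{g/(u+1)}\leq C_1k$. Choose $Q$ violating this inequality. Then $\Lambda\subseteq\Gamma$, and the rows $\mathbf r_\alpha$, $\alpha\in\Lambda$, are independent. By the binomial formula, the columns of the matrix with rows $\mathbf r_\alpha/a!$ are $\C[t]$-linear combinations of the columns of $\mathbf W(v)$. Hence some minor $\Delta(v)$ is a non-zero function.

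The set $\Lambda$ is stable under decreasing any coordinate. So (\ref{entry}) and the Leibniz rule give
\begin{equation}\label{wr}
\text{replacing every $\phi$ by $\theta\phi$ multiplies $\Delta(v)$ by $\theta^\ell$,}
\end{equation}
for any local meromorphic function $\theta$ on $A$. Taking for $\theta$ a local equation of $D\Theta$, we see that the polar divisor of $\Delta(v)$ is at most $\ell D\Theta$. Its order of vanishing at $0$ is therefore at most $\ell D\deg A$, and a suitable $\gamma$ exists.
\end{proof}

\begin{lem}\label{arch}
For large $T$, every admissible form $\xi$ of degree $d$ satisfies, at every infinite place $w$,
$$\frac1d\log|\xi(v)|_w\leq\log\|v\|_w-\Big(\frac{g-u}{2g}-\frac{4g}k\Big)\log T+O(1).$$
\end{lem}

\begin{proof}
We may assume $\|v\|_w=1$. On the universal cover $\C^g$ of $A(\C)$ we have $x_j=\theta_j/\theta_0$, where the $\theta_j$ are theta functions with $\log|\theta_j(z)|\leq O(1+|z|^2)$ and $\theta_0(0)\neq0$. For each monomial $\phi$, the function $\psi=\theta_0^D\phi$ is entire, and $\log|\psi(z)|\leq O(D(1+|z|^2))$.

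Let $z$ lie in a fixed closed polydisc around $0$ on which $\theta_0$ has no zero. Put $Y=(T/D)^{1/2}$, which is at least $1$ for large $T$. Cauchy's inequalities, with radius $Y$ along $v$ and radius $1$ along the basis of $U$, give
$$\Big|\frac{v^{n}\partial_U^\beta\psi(z)}{n!}\Big|\leq\beta!\,Y^{-n}e^{O(DY^2)}\leq T^T\,Y^{-n}e^{O(T)}.$$
In each non-zero term of the determinant, the exponents $n=a-i$ add up to $d$. By (\ref{wr}),
$$\log|\Delta(v)(z)|\leq-d\log Y+\ell T\log T+\log\ell!+O(\ell T).$$
Applying $\partial^\gamma$ at $0$ adds $O(\ell D\log T)$, again by Cauchy's inequalities. This term and $\log\ell!$ are $O(\ell T)$, because $u<g$ and $\log\ell=O(\log T)$. Finally $\log Y=\frac{g-u}{2g}\log T+O(1)$, and $\ell T\leq4gd/k$ by (\ref{degree}).
\end{proof}

At the finite places we define norms of the kind allowed in Lemma \ref{siegel}, for $T$ so large that $kT$ exceeds the primes in $S$.
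\begin{itemize}
\item[(i)] If $p>kT$, take $v_i=\partial_i$ and $r_i=1$.
\item[(ii)] If $p\leq k$ or $p\in S$, take $v_i=\partial_i$ and $r_i=p^{1/(p-1)}$.
\item[(iii)] Otherwise let $\rho=\rho_\p(V,U)$. The residue field is perfect, so the kernel of the $p$-linear map $V_\p\to\Lie A_\p/U_\p$ has dimension $h-\rho$. Choose the basis so that $v_{\rho+1},\ldots,v_h$ reduce into this kernel. Take $r_i=p^{1/(p-1)}$ for $i\leq\rho$ and $r_i=p^{3/p^2}$ for $i>\rho$.
\end{itemize}
Since $\sum_p p^{-2}\log p$ converges,
\begin{equation}\label{volume}
\sum_\p n_\p\nu_\p=\sum_{p\leq kT}\frac{\log p}p\sum_{\p\mid p}n_\p\,\rho_\p(V,U)+O(1).
\end{equation}

\begin{lem}\label{padic}
Every admissible form $\xi$ of degree $d$ satisfies $|\xi(v)|_\p\leq\|v\|_\p^d$ at every finite place.
\end{lem}

\begin{proof}
We may assume that $v=\sum y_iv_i$ has norm $1$, so $|y_i|\leq r_i^{-1}$. Let $\overline{\mathcal R}$ be obtained from $\mathcal R$ by extending scalars to the integers of $\overline{K_\p}$. It suffices to prove $\Delta(v)\in\overline{\mathcal R}$, because the $\partial_i$ preserve $\overline{\mathcal R}$ and its elements take integral values at $0$. Call a power series in $s$ \emph{integral} if its coefficients are operators preserving $\overline{\mathcal R}$.

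In case (i), the factorials in $\mathbf W(v)$ are units. In case (ii), $\exp(sv)$ is integral because $|n!|\geq p^{-n/(p-1)}$. In both cases the entries of $\mathbf W(v)$ lie in $\overline{\mathcal R}$.

Consider case (iii). For $i>\rho$ there is an $\cO_{K_\p}$-linear combination $u_i$ of the basis of $U$ such that $v_i^p-u_i$ acts as zero on $\mathcal R/\p\mathcal R$. As $\p$ is unramified, the operator $P_i=(v_i^p-u_i)/p$ preserves $\overline{\mathcal R}$. Put $\eta=\sum_{i>\rho}y_i^pu_i/p\in U\otimes\overline{K_\p}$. All these operators commute, so
$$\exp(sv+s^p\eta)=\prod_{i\leq\rho}\exp(sy_iv_i)\prod_{i>\rho}\exp\Big(sy_iv_i+\frac{(sy_iv_i)^p}{p}\Big)\exp(-s^py_i^pP_i).$$

We claim that every factor is integral. For $i\leq\rho$ this is as in case (ii). For $i>\rho$, the last factor is integral because $|y_i^p|\leq p^{-3/p}\leq p^{-1/(p-1)}$. For the remaining one we follow Dwork. The series $\exp(z+z^p/p)$ is the product of the Artin--Hasse series, which has $p$-integral coefficients, and the series $\exp(-z^{p^j}/p^j)$ for $j\geq2$. These become integral when $z=sy_iv_i$, because
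$$|y_i^{p^j}/p^j|\leq p^{\,j-3p^{j-2}}\leq p^{-1}\qquad(j\geq2).$$
This proves the claim.

Now replace $\exp(sv)$ by $\exp(sv+s^p\eta)$ in (\ref{entry}). The new matrix has entries in $\overline{\mathcal R}$. Its row $(a,\beta)$ is the old row plus a linear combination of the old rows $(a-pj,\beta+\beta')$, with $j\geq1$ and $|\beta'|=j$. These indices lie in $\Lambda$ because $p>k$, and they have a smaller first coordinate. So the change of rows is unipotent, and $\Delta(v)$ is unchanged.
\end{proof}

\begin{proof}[Proof of Proposition \ref{core}]
For large $T$, let $v$ be the vector given by Lemma \ref{siegel} for the norms above. By Lemma \ref{nonzero}, there is an admissible form with $\xi(v)\neq0$. The product formula for this algebraic number, with Lemmas \ref{arch} and \ref{padic}, gives
$$\hgt(v)\geq\Big(\frac{g-u}{2g}-\frac{4g}k\Big)\log T-O(1).$$
By Lemma \ref{siegel} and (\ref{volume}),
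$$\sum_{p\leq kT}\frac{\log p}p\sum_{\p\mid p}n_\p\,\rho_\p(V,U)\geq h\Big(\frac{g-u}{2g}-\frac{4g}k\Big)\log T-O(1).$$
This holds for all large integers $T$. Let $T\to\infty$ and then $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may enlarge $K$. We may also replace $A$ by an isogenous variety, since for almost all $\p$ an isogeny identifies the reduced Lie algebras together with their $p$-th power maps.

(1) Assume $A=A_1\times\cdots\times A_n$ with geometrically simple factors. Let $V_i$ be the projection to $\Lie A_i$ of $V\cap\Lie(A_1\times\cdots\times A_i)$. Then $\dim V=\sum\dim V_i$. The $p$-th power map is block triangular for this filtration, so $\rho_\p(V)\geq\sum\rho_\p(V_i)$ for almost all $\p$. Condition (\ref{stable}) is vacuous for $A_i$. Proposition \ref{core} with $U=0$ gives $\M(\rho_\p(V_i))\geq\dim V_i/2$, and (1) follows.

(2) Assume that $K$ contains all the conjugates of $L$, and let $U$ be the sum of the eigenspaces other than $V_\sigma$. Endomorphisms commute with the $p$-th power map, so this map sends the eigenspace of a character $\chi$ of $\cO_L$ into the eigenspace of $\chi^p$. Hence, for almost all $\p$,
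$$\rho_\p(V_\sigma,U)=1_{\cP_\sigma}(\p)\,\rho_\p(V_\sigma).$$

Suppose first that $A_{\overline K}$ has no $L$-stable abelian subvarieties other than $0$ and itself. We may assume $h>0$. Let $B$ be any non-zero abelian subvariety. The images of $B$ under the non-zero elements of $L$ generate $A_{\overline K}$. Their Lie algebras all have the same image in $\Lie A/U$, because $L$ acts on this quotient by scalars. Thus $U+\Lie B=\Lie A$, so $u_B=\dim(A/B)$ and (\ref{stable}) holds. Proposition \ref{core} gives $\M(\rho_\p(V_\sigma,U))\geq h^2/2g$. Dividing by the density $1/[L:\Q]$ of $\cP_\sigma$, we obtain $h^2/r$.

In general, by Poincar\'e reducibility, $A$ is $L$-equivariantly isogenous over a finite extension to a product of such varieties, with invariants $h_i$ and $r_i$. The ranks add up, and $\sum h_i^2/r_i\geq h^2/r$ by the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{anumber}]
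The field $L=K$ acts on $A\otimes_\Z\cO_K\cong A^{[K:\Q]}$. For the identity embedding $\sigma$, we have $V_\sigma=\Lie A\otimes e_\sigma$, where $e_\sigma$ is the corresponding idempotent of $K\otimes_\Q L$. So $h=g$ and $r=2g$. The set $\cP_\sigma$ consists of the primes of residue degree one. At almost all of them $e_\sigma$ reduces to an element of $\mathbb F_p\otimes\cO_L$, and therefore $\rho_\p(V_\sigma)=g-a(A_\p)$. Primes of higher degree contribute $O(1)$ to $\sum\log N\p/N\p$, and $\sum_{N\p\leq x}\log N\p/N\p=\log x+O(1)$. The inequality now follows from Theorem \ref{main}(2). It shows that the primes with $a(A_\p)\geq\lfloor g/2\rfloor+1$ have upper logarithmic density less than $1$, which is the last assertion.
\end{proof}

\subsection{Theorem \ref{curves}: auxiliary results and proof}

Fix a jumping number $\lambda\in(0,1)$ with denominator $N$. The curve $Z=Z_\lambda$ is the same for all $\mu\in(0,1)$ with denominator exactly $N$. Put $\cL_\mu=\cO_X(\lfloor\mu F\rfloor)$. For such $\mu$ we have $\lfloor(\mu-\epsilon)F\rfloor=\lfloor\mu F\rfloor-Z$. Twist the residue sequence
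$$0\to\omega_X\to\omega_X(Z)\to\omega_Z\to0$$
by $\cL_\mu^{-1}$. By local vanishing \cite[Theorem 9.4.1]{Laz}, the map taking $q$ to the residue of $q\,dx\wedge dy$ is an isomorphism
\begin{equation}\label{residue}
\cJ(\mu^-)/\cJ(\mu)\cong H^0(Z,\omega_Z\otimes\cL_\mu^{-1})=H^1(Z,\cL_\mu)^*.
\end{equation}
There are finitely many $\mu$, so (\ref{residue}) remains true modulo almost all $\p$, with the same dimensions. We work modulo such a prime, with $p\nmid N$, and omit it from the notation.

Write $p\lambda=a+\lambda'$ with $a=\lfloor p\lambda\rfloor$. Then $\lambda'$ has denominator $N$, and $p\lfloor\lambda F\rfloor\leq aF+\lfloor\lambda'F\rfloor$. So $s\mapsto f^as^p$ is a $p$-linear map $\cL_\lambda\to\cL_{\lambda'}$. It induces
$$\Psi:H^1(Z,\cL_\lambda)\longrightarrow H^1(Z,\cL_{\lambda'}).$$
The following lemma is the two-dimensional form of the comparison used in \cite{MS}, with ranks taken into account.

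\begin{lem}\label{cartier}
For almost all $\p$ we have $m_\p(\lambda)\geq\operatorname{rank}\Psi$. If moreover $\p\in\cP_N$ and $\Psi$ is bijective, then $\tau_\p(t)=\cJ(t)_\p$ for all $t\in[\lambda_0,\lambda]$.
\end{lem}

\begin{proof}
The sequence $0\to\cO_X(-Z)\to\cO_X\to\cO_Z\to0$ is compatible with Frobenius. By duality, the residue sequence is compatible with the traces of Frobenius. Hence $q\mapsto\kappa(f^aq)$ maps $\cJ(\lambda'^-)$ into $\cJ(\lambda^-)$ and $\cJ(\lambda')$ into $\cJ(\lambda)$. Under (\ref{residue}), the induced map on the quotients is the transpose of $\Psi$. By (T1), $\kappa(f^aq)\in\tau_\p(a/p)$, and by (T2), $\tau_\p(\lambda)=\cJ(\lambda)$. This proves the inequality.

If $p\equiv1\pmod N$, then $\lambda'=\lambda$ and $a=(p-1)\lambda$. The $e$-th iterate of the map above is $q\mapsto\kappa^e(f^{(p^e-1)\lambda}q)$. If $\Psi$ is bijective, every iterate is surjective on $\cJ(\lambda^-)/\cJ(\lambda)$. By (T1), the ideal $\tau_\p((1-p^{-e})\lambda)$, which contains $\tau_\p(\lambda)=\cJ(\lambda)$, then contains $\cJ(\lambda^-)$. As $e$ is arbitrary, $\tau_\p(t)\supseteq\cJ(\lambda^-)$ for all $t<\lambda$. The conclusion follows from (T2).
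\end{proof}

\begin{lem}\label{split}
After enlarging $K$, there are abelian varieties $A_j$, one for each $E_j\subseteq Z$ with $h_j>0$, with the following properties.
\begin{itemize}
\item[(a)] The field $L=\Q(\zeta_N)$ acts on $A_j$ up to isogeny, $2\dim A_j/[L:\Q]=h_j+h_j'$, and one of the eigenspaces $V_j\subseteq\Lie A_j$ has dimension $h_j$.
\item[(b)] $\sum h_j\leq m(\lambda)$ and, for almost all $\p$,
$$m(\lambda)-\operatorname{rank}\Psi=\sum_j\big(h_j-\rho_\p(V_j)\big).$$
\end{itemize}
\end{lem}

\begin{proof}
For $E_j\subseteq Z$ we have $E_j\cong\mathbb P^1$ and $F\cdot E_j=0$. So $\cL_\lambda$ has degree $-\sum_{i\sim j}\{\lambda b_i\}$ on $E_j$, and
$$\dim H^1(E_j,\cL_\lambda)=h_j,\qquad\dim H^1(E_j,\cL_{1-\lambda})=h_j'.$$

The normalization of the cover $z^N=f$ of $X$ has algebra $\bigoplus_{l=0}^{N-1}z^l\cL_{l/N}$ \cite[\S3]{EV}. Let $Y_j$ be the preimage of $E_j$. Near a point of $E_j$ there are coordinates $s_1,s_2$ with $E_j=\{s_1=0\}$ in which $f$ is a unit times $s_1^{b_j}s_2^b$. Since $N$ divides $b_j$, the cover is \'etale locally the product of the $s_1$-line and the normalization of $z^N=s_2^b$. So $Y_j$ is a smooth projective curve, possibly disconnected, and
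$$H^1(Y_j,\cO)=\bigoplus_l z^lH^1(E_j,\cL_{l/N}).$$

Let $A_j$ be the isogeny factor of $\operatorname{Pic}^0(Y_j)$ on which the Galois group of the cover acts through primitive characters. Let $V_j$ be the summand with $l/N=\lambda$. The complex conjugate eigenspace has dimension $h_j'$. Since $H_1(A_j,\C)$ is the sum of $\Lie A_j$ and its conjugate, (a) follows. Modulo $\p$, we have $(z^{N\lambda}s)^p=z^{N\lambda'}f^as^p$. Therefore $\rho_\p(V_j)$ is the rank of the map $H^1(E_j,\cL_\lambda)\to H^1(E_j,\cL_{\lambda'})$ induced by $s\mapsto f^as^p$.

Finally, normalizing $Z$ gives the exact sequence
$$\bigoplus_jH^0(E_j,\cL_\lambda)\to\bigoplus_{P}\cL_\lambda|_P\to H^1(Z,\cL_\lambda)\to\bigoplus_jH^1(E_j,\cL_\lambda)\to0,$$
where $P$ runs over the nodes of $Z$. The map $s\mapsto f^as^p$ sends it to the same sequence for $\lambda'$. It is bijective on the second term, because $\lambda F$ is integral near each node. A summand of the first term is non-zero exactly when $\lambda F$ is integral near $E_j$. This condition is the same for $\lambda'$, and in that case the summand is a line, on which the map is bijective. So the corank of $\Psi$ is the corank of the map on the last term, which proves (b).
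\end{proof}

\begin{proof}[Proof of Theorem \ref{curves}]
Put $\delta_\p=\sum_j(h_j-\rho_\p(V_j))$, a non-negative integer. By Lemmas \ref{cartier} and \ref{split}, $m_\p(\lambda)\geq m(\lambda)-\delta_\p$ for almost all $\p$.

Theorem \ref{main}(1) gives $\M(-\delta_\p)\geq-\frac12\sum h_j\geq-m(\lambda)/2$, which proves (1). Theorem \ref{main}(2) gives
$$\M_{\cP_N}(-\delta_\p)\geq-\sum_j\Big(h_j-\frac{h_j^2}{h_j+h_j'}\Big)=-\varepsilon(\lambda),$$
which proves (2). The indicator function of the condition $\delta_\p=0$ is at least $1-\delta_\p$. So this condition has relative lower density at least $1-\varepsilon(\lambda)$ in $\cP_N$. When it holds, $\Psi$ is bijective, and (3) follows from Lemma \ref{cartier}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{threshold}]
We have $\lfloor cb_j\rfloor-a_j\leq1$ for all $j$, and this number is $0$ on the strict transform. So $\cJ(c)=(x,y)$ and $m(c)=1$. For almost all $\p$, the equality $m_\p(c)=1$ then means that $\tau_\p(\lfloor pc\rfloor/p)$ is the unit ideal. By (T1), this is the condition in (a), which thus follows from Theorem \ref{curves}(1).

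For (b), apply Theorem \ref{curves}(3) with $\lambda=c$. If all the $h_j$ vanish, then $\varepsilon(c)=0$ and we are done. Otherwise Lemma \ref{split}(b) shows that exactly one of them is non-zero, say $h_j=1$. The one-dimensional space in (\ref{residue}) then equals its subspace $H^0(E_j,\omega_{E_j}\otimes\cL_c^{-1})$, whose elements vanish on the other components of $Z$. It is generated by the residue of $dx\wedge dy$, which is non-zero on every $E_i$ with $a_i+1=cb_i$. Hence $j=k$. Since $h_k+h_k'\leq n-2$, we conclude that
$$1-\varepsilon(c)=\frac1{h_k+h_k'}\geq\frac1{n-2}.\qedhere$$
\end{proof}

\end{document}
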